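# The Wulff construction in the Hausdorff metric for supercritical percolation and the Ising model on $\mathbb Z^d$ with $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We condition the cluster of the origin in supercritical Bernoulli percolation on $\mathbb Z^d$, $d\ge3$, to be finite and to have at least $n^d$ vertices. We prove that it lies within Hausdorff distance $n^{1-1/(6d)+o(1)}$ of a Wulff crystal. The same holds, at every subcritical temperature, for the droplet created by a deficit of magnetization in the plus phase of the Ising model. We also obtain a power-law error term for the logarithm of the probabilities of these events. The proof has two ingredients: a finite-scale surface tension which is exactly convex, and a surgery which adds volume to a droplet at low cost.

## 1 Introduction

### 1.1 Context

A finite supercritical cluster can be exceptional by its length or by its volume. Long clusters are now well understood for $d\ge3$. Aoun and Khettabi [AK26] proved Ornstein–Zernike asymptotics for finite connections at every $p\in(p_c,1)$, and Fribergh and Hammond [FH26] established the mass gap.

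Clusters of large volume are the subject of the Wulff construction. Their cost is of surface order [ADS80, KZ90]. In the plane, their shape was determined in the Hausdorff metric by Alexander, Chayes and Chayes [ACC90]. For the planar Ising model, Dobrushin, Kotecký and Shlosman [DKS92] located the droplet in the Hausdorff metric with power-law errors. Ioffe and Schonmann [IS98] extended that theory to all subcritical temperatures.

For $d\ge3$, the Wulff construction is due to Cerf [C00, C06], Bodineau [B99], and Cerf and Pisztora [CP00]. By [GM90, B05, B06] it holds up to the critical point. These theorems give $L^1$ convergence of the rescaled droplet, with no rate; see [BIV00] for a comparison with the planar theory.

The obstruction to a stronger statement is the object studied in [AK26]. A filament of length $n$ costs only $e^{-O(n)}$, which is invisible to estimates of precision $e^{o(n^{d-1})}$. The $L^1$ theory therefore allows the droplet to carry filaments longer than itself, or to be pierced by the surrounding phase.

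We exclude such filaments and prove power-law error bounds in every dimension $d\ge3$, up to the critical point. To our knowledge, neither was known.

### 1.2 Basic definitions and properties

Fix $d\ge3$, $q\in\{1,2\}$ and $p\in(p_c(q),1)$. Let $\phi$ be the random-cluster measure on $\mathbb Z^d$, which is Bernoulli percolation when $q=1$. Write $C_0$ for the cluster of $0$, $C_\infty$ for the infinite cluster, $\theta=\phi(0\leftrightarrow\infty)$, and $\Lambda_s=[-s,s]^d\cap\mathbb Z^d$.

Attach independent uniform signs, called *marks*, to the vertices, and let $\mathbb P$ be the joint law of edges and marks. Set $\sigma_x=+1$ on $C_\infty$. On a finite cluster, let $\sigma_x$ be the mark of its lexicographically first vertex. For $q=2$ and $p=1-e^{-2\beta}$, the field $\sigma$ is the plus phase of the Ising model, and $\theta$ is its magnetization [G06].

For a seminorm $\tau$, let $\mathrm{Per}_\tau(G)$ be the integral of $\tau(\text{normal})$ over the reduced boundary of $G$. The *surface tension* is the norm $\tau$ such that, for every convex body $K$,
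$$\lim_{n\to\infty}-n^{1-d}\log\phi(nK\nleftrightarrow\infty)=\mathrm{Per}_\tau(K).\tag{1.1}$$
Its existence is reproved in Proposition 2.8. Let $\mathcal W$ be the dilate of unit volume of $\{x:x\cdot v\le\tau(v)\ \forall v\}$, and set
$$K_N=(N/\theta)^{1/d}\,\mathcal W.$$

We treat two cases together.

* **(P)** $q=1$, $\ \mathcal A_N=\{N\le|C_0|<\infty\}$, and $a_*=\infty$.
* **(I)** $q=2$, $\ \mathcal A_N=\{\sum_{x\in\Lambda_n}\sigma_x\le\theta|\Lambda_n|-2N\}$, and $a_*=\sup\{a:K_a\subset[-1,1]^d\}$.

Throughout, $n$ is a large integer and $N/n^d$ lies in a fixed compact subset of $(0,a_*)$. Constants $c,C$ depend only on $d,p,q$ and this compact set.

### 1.3 Main results

Our first theorem gives the cost of the droplet.

**Theorem 1.1.** *In both cases,*
$$\big|\log\mathbb P(\mathcal A_N)+\mathrm{Per}_\tau(K_N)\big|\le n^{d-4/3}\log^Cn.$$

The main term is of order $n^{d-1}$. Our principal result describes the droplet itself.

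**Theorem 1.2.** *There is $C$ such that the following holds in both cases, with $r=n^{1-1/(6d)}\log^Cn$. Conditionally on $\mathcal A_N$, with probability at least $1-e^{-\log^2n}$, there are a translate $K$ of $K_N$ and a finite cluster $C^*$ with these properties.*

1. *In case (P), $C^*=C_0$. In case (I), $C^*$ has spin $-1$.*
2. *The Hausdorff distance between $C^*$ and $K$ is at most $r$, and every vertex of $C_\infty\cap K$ is within distance $r$ of $\partial K$.*
3. *Every other cluster having a vertex in $\Lambda_{n^2}$ at distance more than $r$ from $\partial K$ has diameter at most $\log^Cn$.*
4. *In case (I), consider any cube in $\Lambda_n$ of side at least $\log^Cn$, at distance more than $r$ from $\partial K$. Its average spin is within $1/\log n$ of $-\theta$ if it lies in $K$, and of $+\theta$ otherwise.*

### 1.4 Idea of the proof

We record the droplet only on a grid of mesh $n^{1/3}$, which costs little entropy. By an inequality of van den Berg, Häggström and Kahn, the cost of separating the two phases inside a cell is submodular in this record. It therefore has a convex extension. Jensen's inequality then replaces an arbitrary droplet by a smooth function, whose cost is an anisotropic total variation. This proves Theorem 1.1 and locates the droplet up to a volume $n^{d-1/6+o(1)}$. Convex extensions are used in a similar way in deterministic homogenization [CT09, CGL10].

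To remove filaments, we cut them where they have few crossings, as Aoun and Khettabi do when choosing the radii of their coarse-graining. Erasing a volume $V$ gains about $V^{(d-1)/d}$ in the exponent. We restore that volume more cheaply by sliding a patch of the existing interface outwards. This is a probabilistic form of the density estimates and volume-fixing variations for minimal surfaces [M12]. A different sliding operation is central to [FH26].

### 1.5 Extensions

We do not expect our exponents to be optimal. Our constraints are inequalities, and the Ising measure is the infinite-volume plus phase. Fixing the volume or magnetization exactly, as in [DKS92], would require a two-sided version of Proposition 3.3. Finite-volume boundary conditions would require block estimates near the wall. We do not treat these variants.

### 1.6 Definitions and inputs

We write $\tilde O(a)$ for a quantity bounded in absolute value by $a\log^Cn$. For $K\subset\mathbb R^d$, $K^s$ is its closed Euclidean $s$-neighbourhood. Diameters, and distances to boxes and blocks, use the sup norm.

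For $E\subset\mathbb Z^d$, $\partial E$ is the edge boundary and $\bar E=E+[0,1)^d$. A finite set $E$ is *sealed* if all edges of $\partial E$ are closed.

Let $\phi_G^\xi$ be the measure on $G$ with boundary condition $\xi$, where $\xi=0$ means free. We use the FKG inequality, finite energy, the domain Markov property and comparison of boundary conditions [G06], together with the following results.

**(A) Supercritical estimates** [GM90, P96, B05]. Uniformly in $\xi$, under $\phi^\xi_{\Lambda_{8s^2}}$, the configuration restricted to $\Lambda_{4s^2}$ has two clusters of diameter at least $s$ with probability at most $Ce^{-cs}$. Also,
$$\phi(s\le\operatorname{diam}C_0<\infty)\le Ce^{-cs},\qquad\phi(\Lambda_s\nleftrightarrow\infty)\le Ce^{-cs^{d-1}}.$$

**(B) Mixing.** Suppose $G$ contains the $s$-neighbourhood of a finite edge set $F$. Then the marginals of $\phi_G^\xi$ and $\phi$ on $F$ are within total variation distance $C|F|e^{-cs}$. For $q=2$, this follows from [DGR20, Corollary 1.4] by monotone coupling.

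**(C) Conditional association** [BHK06]. Condition a random-cluster measure with $q\ge1$ on a finite graph on $\{S\nleftrightarrow T\}$. Then any two functions which increase with the cluster of $S$ and decrease with the cluster of $T$ are nonnegatively correlated.

**(D) Convex extension** [L83]. Let $f$ be a submodular function on the subsets of a finite set $\Sigma$, with $f(\emptyset)=f(\Sigma)=0$. Then $\hat f(u)=\int_{\mathbb R}f(\{u>s\})\,ds$ is convex on $\mathbb R^\Sigma$.

**(E) Stability of the Wulff inequality** [FMP10]. If $G$ has finite perimeter and $0<|G|<\infty$, then
$$\mathrm{Per}_\tau(G)\ge\mathrm{Per}_\tau(\mathcal W)\,|G|^{\frac{d-1}d}\big(1+c\,\alpha(G)^2\big),\qquad\alpha(G)=\min_x\frac{|G\triangle(x+|G|^{1/d}\mathcal W)|}{|G|}.$$

We also use the coarea formula and two classical facts, valid for any seminorm $\tau\le C|\cdot|$. A convex body minimizes $\mathrm{Per}_\tau$ among its bounded supersets. If it has diameter $O(n)$ and $s\le n$, taking its $s$-neighbourhood increases $\mathrm{Per}_\tau$ by $O(sn^{d-2})$.

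## 2 A priori control of the droplet in volume

### 2.1 Coarse-graining

Set $\lambda=\lceil\log^2n\rceil$, $\ell=\ell(n)=\lambda^2$ and $\mathbb B=\Lambda_{n^d}$. A cluster is *large* if its diameter is at least $\lambda$, and *small* otherwise. Define
$$I_x=\mathbf 1\{x\text{ is in a large cluster}\},\qquad J_x=(1-I_x)\mathbf 1\{\sigma_x=-1\},\qquad\theta'=\tfrac{1-\theta}2.$$

Both variables are determined in $x+\Lambda_\lambda$. By (A) and (B), their conditional means given the exterior of $x+\Lambda_{2\lambda}$ are within $Ce^{-c\lambda}$ of $\theta$ and $\theta'$ respectively. Split a finite set $A$ into residue classes modulo $4\lambda+1$. The Azuma–Hoeffding bound in each class and Hölder's inequality give
$$\mathbb P\Big(\Big|\sum_{x\in A}(I_x-\theta)\Big|\ge s+Ce^{-c\lambda}|A|\Big)\le2\exp\Big(-\frac{cs^2}{\lambda^d|A|}\Big).\tag{2.1}$$
The same holds for $J_x-\theta'$. Both bounds also hold conditionally on the configuration at distance more than $2\lambda$ from $A$.

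**Blocks.** The blocks are $B_u=(\ell u+[0,\ell)^d)\cap\mathbb Z^d$. Two blocks are adjacent if their indices are at distance $1$. Call $B_u$ *good* if the following two conditions hold, and *bad* otherwise.

* The configuration in $\ell u+\Lambda_{4\ell}$ has at most one cluster of diameter at least $\lambda$.
* On $B_u$ and on each adjacent block, the averages of $I$ and $J$ are within $1/\lambda$ of $\theta$ and $\theta'$.

For a good block the cluster in the first condition exists, and we call it the *giant*. It contains every $x$ with $I_x=1$ in $B_u$ or an adjacent block. Hence giants of adjacent good blocks intersect.

**Lemma 2.1.** *Let $\Gamma$ be a set of $k$ blocks, and let $Z(\Gamma)=\bigcup_{B_u\in\Gamma}(\ell u+\Lambda_{8\ell})$. Given the configuration outside $Z(\Gamma)$, all blocks of $\Gamma$ are bad with probability at most $e^{-c\lambda k}$.*

*Proof.* For one block, use (A) and (2.1), where the exponent is $c\lambda^{d-2}\ge c\lambda$. In general, select at least $17^{-d}k$ blocks whose boxes $\ell u+\Lambda_{8\ell}$ are disjoint. ∎

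The next proof follows Alexander [A98].

**Lemma 2.2.** *Let $H$ be a rectangular box with sides at most $n$, and let $H^+$ be its $100\ell$-neighbourhood. For every configuration $a$ on $H$ and all $\xi,\xi'$, we have $\phi^\xi_{H^+}(a)\le2\phi^{\xi'}_{H^+}(a)$.*

*Proof.* Let $g$ be the configuration in the annulus at distances between $30\ell$ and $70\ell$ from $H$. If $g$ has only one cluster crossing the annulus, it determines the boundary condition induced inside. Then $\phi_{H^+}^\xi(a\mid g)$ does not depend on $\xi$, and
$$\frac{\phi_{H^+}^\xi(a)}{\phi_{H^+}^{\xi'}(a)}=\frac{\phi_{H^+}^\xi(g)}{\phi_{H^+}^\xi(g\mid a)}\cdot\frac{\phi_{H^+}^{\xi'}(g\mid a)}{\phi_{H^+}^{\xi'}(g)}.$$
By (B), these four laws of $g$ are within $o(1)$ of its law under $\phi$. With probability $1-o(1)$, a connected layer of blocks in the middle of the annulus is entirely good, so the crossing cluster is unique. Thus some such $g$ makes both fractions $1+o(1)$. ∎

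**The typical event.** Let $\mathcal T$ be the event that:

* every finite cluster meeting $\mathbb B$ has diameter less than $n^d/4$;
* at most $n^{d-1}$ blocks in $\mathbb B$ are bad;
* for every $A\subset\mathbb B$ with $|\partial A|\le\ell^{d+1}n^{d-1}$, both $|\sum_A(I_x-\theta)|$ and $|\sum_A(J_x-\theta')|$ are at most $n^{d-1/3}$.

A finite set is determined by its boundary. So the last item concerns $\exp\tilde O(n^{d-1})$ sets, each of volume $\tilde O(n^d)$. By (A), Lemma 2.1 and (2.1),
$$\mathbb P(\mathcal T^c)\le e^{-c\lambda n^{d-1}}.\tag{2.2}$$
From now on, only blocks in $\mathbb B$ are counted.

**Hulls.** Let $\mathcal C$ be a union of large finite clusters meeting $\Lambda_n$. Its *hull* is the union of $\mathcal C$ and all small clusters which meet a block meeting $\mathcal C$.

**Lemma 2.3.** *The hull $E$ is sealed, and $\mathcal C=\{x\in E:I_x=1\}$. Every edge of $\partial E$ is within distance $3\ell$ of a bad block. In particular, $|\partial E|\le C\ell^dn^{d-1}$ on $\mathcal T$.*

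*Proof.* The first sentence follows from the definition. Suppose all $B_v$ with $\|v-u\|_\infty\le2$ are good. Exactly one large cluster meets these blocks, and it meets all of them. If it is in $\mathcal C$, they are contained in $E$. Otherwise $E$ avoids $B_u$ and the adjacent blocks. In either case no edge of $\partial E$ touches $B_u$. ∎

### 2.2 A convex surface tension at finite scale

For $L$ large, let $Q=[0,L)^d\cap\mathbb Z^d$. Let $Q^\circ$ be the concentric cube whose $100\ell(L)$-neighbourhood is $Q$. The *shell* $\Sigma$ consists of $Q\setminus Q^\circ$ and the boundary vertices of $Q^\circ$. For $A\subset\mathbb Z^d$, define
$$f(A)=-\log\phi_Q^0(\Sigma\cap A\nleftrightarrow\Sigma\setminus A).$$

**Lemma 2.4.** *The function $f$ is submodular.*

*Proof.* For $\eta\in\{-1,0,1\}^Q$, let $g(\eta)=\phi^0_Q(\{\eta=1\}\nleftrightarrow\{\eta=-1\})>0$. We show that $\log g$ is supermodular. On a product of chains, it suffices to check this when two coordinates $x,y$ each vary between $0$ and one sign.

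Let $S$ and $T$ be the sets of other vertices labelled $1$ and $-1$. Put $\nu=\phi_Q^0(\cdot\mid S\nleftrightarrow T)$, and display only the labels of $x,y$. By (C),
$$\frac{g(1,1)}{g(0,0)}=\nu(x\nleftrightarrow T,\ y\nleftrightarrow T)\ge\frac{g(1,0)}{g(0,0)}\cdot\frac{g(0,1)}{g(0,0)}.$$
The same holds for two negative labels. Again by (C),
$$\frac{g(1,-1)}{g(0,0)}\le\nu(x\nleftrightarrow T,\ y\nleftrightarrow S)\le\frac{g(1,0)}{g(0,0)}\cdot\frac{g(0,-1)}{g(0,0)}.$$
These are the required inequalities. ∎

By (D), and since $f(A)=f(A^c)$, the formula
$$\tau_L(v)=L^{-d}\hat f(x\mapsto v\cdot x)$$
defines a seminorm. It is invariant under the lattice symmetries. Closing the edges of $\partial A$ in $Q$ shows that $\tau_L\le C|\cdot|$. Closing the edges at one vertex shows that changing its label changes $f$ by at most $C$. Hence
$$|\hat f(u)-\hat f(u')|\le C\sum_{x\in\Sigma}|u(x)-u'(x)|.\tag{2.3}$$
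Write $f_x,\hat f_x$ for the corresponding functions on $x+Q$.

Now take $n^{1/3}/2\le L\le n^{1/3}$ and $R=n^{2/3}$. Fix a smooth probability density $\chi$ supported in the unit ball. For $G\subset\mathbb R^d$, put $u_G=\mathbf 1_G*R^{-d}\chi(\cdot/R)$.

**Lemma 2.5.** *If $G$ is bounded and has perimeter $\tilde O(n^{d-1})$, then*
$$L^{-d}\sum_{x\in\mathbb Z^d}\hat f_x(u_G)=\int\tau_L(\nabla u_G)+\tilde O(n^{d-4/3}).$$

*Proof.* Let $M(y)$ be the supremum of $|\nabla^2u_G|$ within distance $dL$ of $y$. It is at most $CR^{-d-1}$ times the perimeter of $G$ in the ball of radius $2R$ around $y$. Thus $\int M=\tilde O(n^{d-1}/R)$.

For $y\in x+[0,1)^d$, compare $u_G$ on $x+Q$ with its tangent at $y$. Adding a constant does not change $\hat f_x$, so (2.3) gives
$$|L^{-d}\hat f_x(u_G)-\tau_L(\nabla u_G(y))|\le CL^{2-d}|\Sigma|M(y)\le C\ell LM(y).$$
Integrate over $y$. ∎

For $z\in Q$, tile $\mathbb Z^d$ by the cubes $x+Q$ with $x\in z+L\mathbb Z^d$. Let $\mathbb S_z$ be the union of their shells, an infinite connected set. For finite $A$, set
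$$F_z(A)=\sum_{x\in z+L\mathbb Z^d}f_x(A),\qquad b_z(A)=\#\{e\in\partial A:e\subset\mathbb S_z\}.$$
Both depend only on $A\cap\mathbb S_z$. The average of $b_z(A)$ over $z$ is at most $C\ell|\partial A|/L$.

**Proposition 2.6 (Energy and entropy).** *For $a\ge0$, the probability that some sealed $E\subset\mathbb B$ satisfies*
$$|\partial E|\le\ell^{d+1}n^{d-1}\quad\text{and}\quad\int\tau_L(\nabla u_{\bar E})\ge a$$
*is at most $\exp\{-a+\tilde O(n^{d-4/3})\}$.*

*Proof.* Fix $z$ and $A\subset\mathbb S_z$. If a sealed set has trace $A$ on $\mathbb S_z$, the disconnection defining $f_x(A)$ occurs in every cube of the tiling. These events are decreasing and the cubes are disjoint. By comparison with free boundary conditions, their intersection has probability at most $e^{-F_z(A)}$.

A finite trace is determined by its boundary in $\mathbb S_z$. So at most $n^{C_1j}$ traces of subsets of $\mathbb B$ have $b_z=j$. A union bound gives, for every $s$,
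$$\mathbb P\big(\exists z,\ \exists E\subset\mathbb B\text{ sealed}:\ F_z(E)-(C_1+1)b_z(E)\log n\ge s\big)\le2L^de^{-s}.\tag{2.4}$$

On $\mathbb Z^d$, the function $u_{\bar E}$ is a convex combination of translates of $\mathbf 1_E$. By convexity of $\hat f$,
$$L^{-d}\sum_{z\in Q}F_z(E)=L^{-d}\sum_{x\in\mathbb Z^d}f_x(E)\ge L^{-d}\sum_{x\in\mathbb Z^d}\hat f_x(u_{\bar E}).$$
For $E$ as in the statement, Lemma 2.5 shows that the expression in (2.4) has average over $z$ at least $a-\tilde O(n^{d-4/3})$. Some $z$ attains at least this average. ∎

**Proposition 2.7.** *Let $K$ be a convex body of diameter $O(n)$. There is an event $\mathcal D$, depending only on edges in $K^{5R}\setminus K^R$, on which no open path from $K^R$ leaves $K^{5R}$, and such that*
$$\phi(\mathcal D)\ge\exp\{-\mathrm{Per}_{\tau_L}(K)-\tilde O(n^{d-4/3})\}.$$

*Proof.* Put $u=u_{K^{3R}}$ and $A_s=\{x\in\mathbb Z^d:u(x)>s\}$ for $0<s<1$. These sets lie between $K^{2R}\cap\mathbb Z^d$ and $K^{4R}$. Moreover,
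$$\int\tau_L(\nabla u)\le\mathrm{Per}_{\tau_L}(K^{3R}),\qquad\int_0^1|\partial A_s|\,ds\le Cn^{d-1}.$$
Average over $s$ and $z$, and use Lemma 2.5. This yields $A=A_s$ and $z$ with
$$F_z(A)+b_z(A)\log\tfrac2{1-p}\le\mathrm{Per}_{\tau_L}(K)+\tilde O(n^{d-4/3}).$$

At most $b_z(A)$ cubes $x+Q$ of the tiling have a shell meeting both $A$ and $A^c$. In each of them, require that no open path in $x+Q^\circ$ joins these two parts of the shell. By Lemma 2.2, with $L$ in place of $n$, this has probability at least $\frac12e^{-f_x(A)}$ given the exterior of $x+Q$. Also require the $b_z(A)$ boundary edges in $\mathbb S_z$ to be closed.

The resulting event $\mathcal D$ has the required probability, by FKG. On it, $\mathbb S_z\cap A\nleftrightarrow\mathbb S_z\setminus A$. Every path from $K^R$ leaving $K^{5R}$ meets both sets. ∎

**Proposition 2.8.** *The seminorms $\tau_L$ converge to a norm $\tau$ satisfying (1.1), and*
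$$|\tau_L(v)-\tau(v)|\le|v|\,L^{-1}\log^CL.$$

*Proof.* We claim that, uniformly over convex bodies $K\subset[-n/2,n/2]^d$,
$$\log\phi(K^{2R}\nleftrightarrow\infty)=-\mathrm{Per}_{\tau_L}(K)+\tilde O(n^{d-4/3}).\tag{2.5}$$
The lower bound is Proposition 2.7 applied to $K^R$.

For the upper bound, work on $\mathcal T\cap\{K^{2R}\nleftrightarrow\infty\}$. Take the hull of the large clusters meeting $K^{2R}$, and add all small clusters meeting $K^{2R}$. This adds boundary edges only within distance $C\lambda$ of $\partial K^{2R}$. The resulting sealed set $E$ has $|\partial E|\le C\ell^dn^{d-1}$, and $u_{\bar E}=1$ on $K$. By coarea, $\int\tau_L(\nabla u_{\bar E})\ge\mathrm{Per}_{\tau_L}(K)$. Proposition 2.6 and (2.2) prove (2.5).

Given $L\le L'\le2L$, take $n=(2L)^3$. Let $K$ be a cylinder of radius $n/4$ and height $1$, with unit axis $v$. Then
$$\mathrm{Per}_{\tau_L}(K)=c_dn^{d-1}\tau_L(v)+O(n^{d-2}).$$
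The left side of (2.5) does not depend on $L$. Hence $|\tau_L(v)-\tau_{L'}(v)|\le L^{-1}\log^CL$. Summing over dyadic scales gives the limit and the rate.

Equation (1.1) follows from (2.5) and monotonicity in $K$. A seminorm invariant under the lattice symmetries is either zero or a norm. The last bound in (A) excludes zero. ∎

### 2.3 Proof of Theorem 1.1

On $\mathcal A_N$, define the *droplet* $\mathcal C$ as $C_0$ in case (P), and as the union of the large minus clusters meeting $\Lambda_n$ in case (I). From now on, $E$ is its hull. We prove the theorem together with the following statement.

**Proposition 2.9.** *Let $V_0=n^{d-1/6}\log^Cn$ with $C$ large. Let $\mathcal G_N$ be the event that $\mathcal A_N\cap\mathcal T$ occurs and $|E\triangle(K\cap\mathbb Z^d)|\le V_0$ for some translate $K$ of $K_N$. Then $\mathbb P(\mathcal G_N\mid\mathcal A_N)\ge1-e^{-n}$.*

*Proof of Theorem 1.1 and Proposition 2.9.* By Proposition 2.8, we may replace $\tau_L$ by $\tau$ in Propositions 2.6 and 2.7.

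**Lower bound.** Take $K=(1+C_2n^{-1/3})K_N$ and condition on the event $\mathcal D$ of Proposition 2.7. By (B), (2.1) and Lemma 2.1, the following hold together with conditional probability at least $\theta-o(1)$:

* $I_0=1$, and all blocks within distance $\ell$ of $K$ are good;
* $\sum_{x\in K}I_x\ge\theta|K|-Cn^{d-1/3}$;
* the sum of $J_x$ over $\Lambda_n\setminus(K^{6R}\setminus K)$ is at least $\theta'|\Lambda_n|-Cn^{d-1/3}$.

Here $C$ does not depend on $C_2$. The cluster $C_0$ is then finite and contains all $x\in K$ with $I_x=1$. For $C_2$ large, this gives $\mathcal A_N$ in case (P).

In case (I), $\mathcal A_N$ says that $\Lambda_n$ contains at least $\theta'|\Lambda_n|+N$ minus spins. Since $K\subset[-n,n]^d$, it holds if moreover $C_0$ has spin $-1$. This costs a factor $1/2$.

**Upper bound.** Put $v=N/\theta$. On $\mathcal A_N\cap\mathcal T$, Lemma 2.3 gives
$$|E|\ge v-Cn^{d-1/3},\quad\text{and in case (I),}\quad|E\cap\Lambda_n|\ge v-Cn^{d-1/3}.\tag{2.6}$$

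For $G\subset\mathbb R^d$, let $\Delta(G)=1\wedge\min_x|G\triangle(x+K_N)|/v$. With $y=|G|/v$, we have $\Delta(G)\le y\alpha(G)+|y-1|$. Considering $y<1$, $1\le y\le2$ and $y>2$ separately, (E) yields
$$\mathrm{Per}_\tau(G)\ge\mathrm{Per}_\tau(K_N)\big(1+c\Delta(G)^2-C(1-y)_+\big).$$

Apply this to $G_s=\{u_{\bar E}>s\}$. These sets satisfy
$$\int_0^1|G_s\triangle\bar E|\,ds=\|u_{\bar E}-\mathbf 1_{\bar E}\|_1\le CR|\partial E|=\tilde O(n^{d-1/3}).$$
Coarea and (2.6) now give
$$\int\tau(\nabla u_{\bar E})\ge\mathrm{Per}_\tau(K_N)+cn^{d-1}\Delta(\bar E)^2-\tilde O(n^{d-4/3}).$$

Proposition 2.6 and (2.2) complete the proof of Theorem 1.1. They also show that, for $C$ large, the event $\mathcal T^c\cup\{\Delta(\bar E)>n^{-1/6}\log^Cn\}$ has conditional probability at most $e^{-n}$. Passing from volumes to lattice points costs only $O(n^{d-1})$. ∎

## 3 Extension of the Dobrushin–Kotecký–Shlosman theory

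The error in Theorem 1.1 is still far larger than the cost of a filament. We therefore compare probabilities directly, by modifying configurations.

### 3.1 Cutting and repairing

Call a vertex *black* if it lies in $C_0$ in case (P), or if it lies in $\Lambda_n$ and has spin $-1$ in case (I).

For $j\ge1$, let $\mathcal A_N(j)$ be the event that one can close at most $j$ edges of $\mathbb B$, and then *select* at most $j$ finite clusters contained in $\mathbb B$, so that:

* in case (P), the selected clusters have at least $N$ vertices in total;
* in case (I), $\mathcal A_N$ holds once the selected clusters are given spin $-1$.

Closing an edge splits at most one cluster in two. Its effect on black vertices can thus be undone by selecting two more clusters.

**Lemma 3.1.** $\mathbb P(\mathcal A_N(j))\le n^{Cj}\,\mathbb P(\mathcal A_N)$.

*Proof.* Choosing and closing the edges costs a factor $n^{Cj}$, by finite energy. In case (I), it remains to change at most $j$ marks, at a similar cost.

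In case (P) we concatenate, in the spirit of [KS78]. The weight of a family of disjoint finite connected graphs is the probability that they are all clusters.

If two members are joined by a lattice edge, add that edge. This multiplies the weight by $p/(1-p)$. If no two members are adjacent, first translate one by unit steps until it becomes adjacent to another. The translation does not decrease the weight, since shared closed edges are now counted only once.

After at most $j-1$ mergers we obtain one connected graph of the same total volume. Translate it to contain $0$. The original family is recovered from the added edges and the original positions of its members. There are at most $n^{Cj}$ choices for these data. ∎

Let $Z$ be a finite vertex set. The *pieces* are the clusters of the configuration restricted to $\mathbb Z^d\setminus Z$. A piece is *affected* if it has a lattice neighbour in $Z$. An unaffected piece remains a cluster, with the same spin, whatever the marks in $Z$ and the edges touching $Z$ are.

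Let $\mathcal L$ be the set of blocks at index distance exactly $6$ from the blocks meeting $Z$. Let $Z^+$ be the union of the blocks at index distance at most $6$. Put
$$\kappa(Z)=\#\{\text{components of good blocks of }\mathcal L\}+\ell^d\,\#\{\text{bad blocks of }\mathcal L\}.$$

**Lemma 3.2.** *On $\mathcal A_N\cap\mathcal T$, at most $\kappa(Z)$ affected pieces contain a black vertex outside $Z^+$. These pieces are contained in $E$.*

*Proof.* Such a piece is large, so it lies in $\mathcal C$. It also meets a block of $\mathcal L$. If that block is good, the piece contains its giant, which avoids $Z$. It then contains the giants of the whole component of good blocks of $\mathcal L$. A bad block meets at most $\ell^d$ pieces. ∎

### 3.2 The price of additional volume

**Proposition 3.3.** *Let $\rho_1=\lfloor n^{1-1/(12d)}\rfloor$. For $1\le V\le2V_0$,*
$$\mathbb P(\mathcal A_{N+V})\ge\mathbb P(\mathcal A_N)\exp\big\{-\tilde O\big(V^{\frac{d-2}{d-1}}+V/\rho_1\big)\big\}.$$

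*Proof.* Set $t=\ell^{d+4}$. We prove that, for every integer $\rho\in[t^{2d},\rho_1]$,
$$\mathbb P(\mathcal A_{N+\theta t\rho^{d-1}/2})\ge e^{-\tilde O(\rho^{d-2})}\,\mathbb P(\mathcal A_N).\tag{3.1}$$
To deduce the proposition, take the smallest admissible $\rho$ for which the gain is at least $V$. If there is none, iterate (3.1) with $\rho=\rho_1$. This only requires slightly enlarging the compact range of $N/n^d$.

**Step 1: a column.** Fix a configuration in $\mathcal G_N$ and a corresponding $K$. In case (P), let $\Lambda'$ be a cube concentric with $K$, of twice its diameter. In case (I), let $\Lambda'=\Lambda_{(1-c)n}$, with $c$ small. By (2.6) and the definition of $a_*$, the convex set $K$ contains a cube of side $cn$ lying in $\Lambda'$, and the height of $\Lambda'$ exceeds that of $K$ by at least $cn$.

For $y\in\mathbb Z^{d-1}$, let $D=y+\{0,\dots,\rho-1\}^{d-1}$. The *levels* of the column $D\times\mathbb Z$ are the sets $D_h=D\times\{h\}$. For at least $cn^{d-1}$ values of $y$, there are $cn$ levels contained in $\Lambda'\cap K$ and $cn$ levels contained in $\Lambda'\setminus K$.

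There are at most $n^{d-1}$ bad blocks, and $V_0=o(n^d)$. By Markov's inequality, one of these columns has all the following properties:

* at most $C\rho^{d-1}$ bad blocks are within distance $10t$ of it;
* at most $Ct\rho^{d-2}$ bad blocks are within distance $10t$ of its lateral boundary;
* it contains $o(n\rho^{d-1})$ vertices of $E\triangle K$.

**Step 2: two levels.** Call a level *clean* if at most $\rho^{d-2}/\ell^{d+1}$ bad blocks are within distance $10\ell$ of it, and at most $t\rho^{d-2}$ are within distance $10t$. At most $C\ell^{d+2}\rho=o(n)$ levels are not clean.

A clean level contains at most $C\rho^{d-2}/\ell$ edges of $\partial E$. By the Poincaré inequality in $D$, the density of $E$ there is either $1-o(1)$ or $o(1)$. Call the clean level *full* or *empty* accordingly. On all levels within distance $5t$, the density is the same up to $C\ell^dt/\rho=o(1)$.

By Step 1, $\Lambda'$ contains both full and empty levels. Choose a closest pair in $\Lambda'$, with $D_{h_0}$ full and $D_{h_1}$ empty. No level between them is clean, so
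$$5t<|h_1-h_0|\le C\ell^{d+2}\rho.$$
We assume $h_0<h_1$; otherwise we slide downwards. Define
$$H=D\times[h_0,h_1],\quad H'=H+te_d,\quad T=D\times(h_1,h_1+t],\quad S=D\times[h_0,h_0+t).$$
Thus $H\cup T=S\cup H'$, and in case (I) this box lies in $\Lambda_n$. Let $O$ be the complement of its $100\ell$-neighbourhood.

**Step 3: sliding.** There are at most $n^C$ possibilities for $H$ and the direction. Fix one which is chosen on a subset of $\mathcal G_N$ of probability at least $n^{-C}\mathbb P(\mathcal A_N)$.

Consider the configurations $\tilde\omega$ which, for some $\omega$ in this subset, agree with $\omega$ on $O$ and with the translate of $\omega|_H$ on $H'$. Marks are included. By Lemma 2.2 and translation invariance, these configurations have probability at least $n^{-C}\mathbb P(\mathcal A_N)/2$.

By Lemma 2.1, at the cost of another factor $2$, we may require that all blocks at depth at least $10\ell$ in $S$ are good in $\tilde\omega$. By Lemma 3.1, it now suffices to show that every such $\tilde\omega$ lies in
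$$\mathcal A_{N+\theta t\rho^{d-1}/2}(j),\qquad j=\tilde O(\rho^{d-2}).\tag{3.2}$$

Let $E$ be the hull of the droplet of $\omega$. Define $\psi(x)=x-te_d$ on $S\cup H'$, and $\psi(x)=x$ elsewhere. Put $E'=\psi^{-1}(E)$.

The edges of $\partial E'$ inside $O$ or inside $H'$ are closed in $\tilde\omega$. Every other edge of $\partial E'$ is within distance $2t$ of $D_{h_0}$, $D_{h_1}$ or the lateral boundary. It is also within distance $t+1$ of $\partial E$, hence within $2t$ of a bad block of $\omega$. There are thus at most $Ct^{d+1}\rho^{d-2}$ such edges. Close them, so that $E'$ is sealed.

**Step 4: counting black vertices.** Apply Lemma 3.2 to $\omega$ with $Z=(O\cup H)^c$. The layer $\mathcal L$ has at most two components and $\tilde O(\rho^{d-2})$ bad blocks. Removing a block creates a bounded number of components, so $\kappa(Z)=\tilde O(\rho^{d-2})$.

After the slide, the pieces of Lemma 3.2 lie in $E'$, hence in finite clusters. Select these clusters, and in case (P) also the image of $C_0$ if it is unaffected. This retains all black vertices of $\omega$ outside $Z^+$, which now lie in $O\cup H'$.

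Put $\theta_0=0$ in case (P) and $\theta_0=\theta'$ in case (I). We have
$$|Z^+\setminus T|\le C\ell^{d+3}\rho^{d-1}=o(|T|).$$
Since $D_{h_1}$ is empty, $|E\cap T|=o(|T|)$, and good blocks cover all but $o(|T|)$ of $T$. We therefore lose at most $(\theta_0+o(1))|T|$ black vertices.

Before the closing, the giants of the deep blocks of $S$ lie in one cluster, which occupies at least $(\theta-o(1))|S|$ vertices of $S$. Since $D_{h_0}$ is full, all but $o(|S|)$ of these vertices are in $E'$. After the closing, those in $E'$ lie in $\tilde O(\rho^{d-2})$ finite clusters, which we select. In case (I), small minus clusters contribute another $(\theta'-o(1))|S|$ vertices of $S$.

The net gain is at least $(\theta-o(1))t\rho^{d-1}$. This proves (3.2). ∎

### 3.3 Geometry of typical droplets

On $\mathcal G_N$, fix $K$ and define
$$X_s=\{x\in\mathbb Z^d:\operatorname{dist}(x,\partial K)>s\},\qquad r_0=\ell^{d+3}V_0^{1/d}.$$

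**Proposition 3.4.** *Let $k_0=\lceil\log^Cn\rceil$ with $C$ large. Conditionally on $\mathcal A_N$, the probability that $\mathcal G_N$ occurs and at least $k_0$ bad blocks meet $X_{r_0}$ is at most $e^{-2\lambda}$.*

*Proof.* Fix a configuration in this event.

**Step 1: where to cut.** Let $k(s)$ be the number of bad blocks meeting $X_s$, and set
$$V(s)=|(E\triangle K)\cap X_s|,\qquad\Phi(s)=k(s)+V(s)/V_0^{1/d}.$$
These functions are nonincreasing, with $\Phi(0)\le n^d$ and $\Phi(r_0)\ge k_0$. Put $h=100d\ell$. By the pigeonhole principle, some $s\in[h,r_0-h]$ satisfies
$$\Phi(s-h)\le\Big(1+\frac{Ch\log n}{r_0}\Big)\Phi(s+h).$$
Consequently,
$$k(s-h)-k(s+h)\le n^{-1/2}\Phi(s),\qquad V(s-h)-V(s+h)\le\ell^{-d-1}\Phi(s).\tag{3.3}$$

Put $k=k(s)$ and $F=(E\triangle K)\cap X_s$. An edge of $\partial F$ either belongs to $\partial E$ or leaves $X_s$. The isoperimetric inequality and Lemma 2.3 give
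$$|F|^{\frac{d-1}d}\le C\ell^dk(s-h)+2d\big(V(s)-V(s+1)\big)\le C\ell^dk+C\Phi(s)/\ell.$$
Since $|F|\le V_0$, we also have $\Phi(s)\le k+|F|^{(d-1)/d}$. Therefore
$$k_0\le\Phi(s)\le C\ell^dk,\qquad|F|\le C(\ell^dk)^{\frac d{d-1}}.\tag{3.4}$$

**Step 2: erasing the defects.** Let $\Gamma$ be the set of the $k$ bad blocks meeting $X_s$, and put $Z=Z(\Gamma)$. Let $\tilde\omega$ be obtained by any modification of the marks in $Z$ and the edges touching $Z$. We claim that
$$\tilde\omega\in\mathcal A_{N-v_k}(Ck),\qquad v_k=C\ell^dk+\min\big\{V_0,\ C(\ell^dk)^{\frac d{d-1}}\big\}.\tag{3.5}$$

Put $E'=E\triangle F$. This set agrees with $K$ on $X_s$ and with $E$ elsewhere. No edge of $\partial E'$ has both endpoints in $X_s$. The others are of two kinds.

* Exactly one endpoint is in $X_s$. The other endpoint then lies in $(E\triangle K)\cap(X_{s-1}\setminus X_s)$.
* Neither endpoint is in $X_s$. The edge then belongs to $\partial E$, so it is closed in $\tilde\omega$ unless it touches $Z$. In that case it is within distance $3\ell$ of a bad block meeting $X_{s-h}$ but not $X_{s+h}$.

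By (3.3) and (3.4), closing at most $Ck$ edges seals $E'$.

The layer $\mathcal L$ around $Z$ has at most $Ck$ blocks. Its bad blocks meet $X_{s-h}$ but are not in $\Gamma$. By (3.3) and (3.4), there are at most $k/\ell^d$ of them. Hence $\kappa(Z)\le Ck$.

After the closing, the pieces of Lemma 3.2 split into at most $Ck$ parts. Select the clusters containing the parts inside $E'$. The other parts lie in $E\setminus E'\subset F$. Black vertices of unaffected pieces are retained with at most $Ck$ further selections. We lose at most $|Z^+|+|F|$ black vertices, which proves (3.5).

**Step 3: summation.** Fix a deterministic set $\Gamma$ of $k$ blocks. The event that all modifications in $Z(\Gamma)$ satisfy (3.5) is determined outside $Z(\Gamma)$, and is contained in $\mathcal A_{N-v_k}(Ck)$. By Lemmas 2.1 and 3.1, the probability that Step 2 produces this $\Gamma$ is at most
$$e^{-c\lambda k}\,n^{Ck}\,\mathbb P(\mathcal A_{N-v_k}).$$

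Since $k\le n^{d-1}$, we have $v_k\le2V_0$. Moreover,
$$v_k^{\frac{d-2}{d-1}}=\tilde O\big(k^{1-\frac1{(d-1)^2}}\big),\qquad\frac{v_k}{\rho_1}\le v_k^{\frac{d-1}d}\,\frac{(2V_0)^{1/d}}{\rho_1}=\tilde O\big(kn^{-\frac1{12d}}\big).$$
The implicit powers of $\log n$ do not depend on $k_0$, while $k\ge ck_0/\ell^d$ by (3.4). If $k_0$ is a large enough power of $\log n$, Proposition 3.3 therefore gives
$$\mathbb P(\mathcal A_{N-v_k})\le e^k\,\mathbb P(\mathcal A_N).$$

There are at most $n^{Ck}$ choices of $\Gamma$, and $\lambda\ge\log^2n$. Summing over $\Gamma$ and over $k\ge ck_0/\ell^d$ proves the proposition. ∎

*Proof of Theorem 1.2.* By Propositions 2.9 and 3.4, we may assume that $\mathcal G_N$ occurs and that fewer than $k_0$ bad blocks meet $X_{r_0}$.

Let $B_u$ meet $X_{2r_0}\cap\Lambda_{n^d/2}$. Consider the cube of blocks with indices in $u+\Lambda_{10k_0}$, which lies in $X_{r_0}$. In each coordinate direction, fewer than $k_0$ hyperplane sections of this cube contain a bad block. The union of the other sections, over all directions, is connected. Their giants therefore lie in a single cluster $C(u)$.

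A cluster meeting $B_u$ with diameter at least $30k_0\ell$ leaves the cube. It crosses one of the good sections, so it equals $C(u)$. Also $C(u)=C(u')$ for adjacent blocks, since some hyperplane has no bad block in either cube.

The parts of $X_{2r_0}\cap\Lambda_{n^d/2}$ inside and outside $K$ each meet a connected set of blocks. Thus $C(u)$ takes one value $C^*$ inside and one value outside.

The outside cluster has diameter at least $n^d/4$, so it is $C_\infty$ by the definition of $\mathcal T$. The cluster $C^*$ occupies a positive fraction of $K$. Since $|(K\cap\mathbb Z^d)\setminus E|=o(n^d)$, it meets $E$, and hence belongs to the droplet. This proves item 1.

We have shown that $C^*$ and $C_\infty$ are the only clusters of diameter at least $30k_0\ell$ meeting the inside and outside regions, respectively. Every point of the inside region is within distance $Ck_0\ell$ of $C^*$. Every point of $K$ is within distance $Cr_0$ of that region. Items 2 and 3 follow.

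Finally, apart from $O(k_0^{d+1})$ blocks near bad ones, each block $B_u$ considered above is good and has its giant in $C(u)$. In case (I), its average spin is
$$1-2(\theta'+\theta)+O(1/\lambda)=-\theta+O(1/\lambda)$$
inside $K$, and $1-2\theta'+O(1/\lambda)=\theta+O(1/\lambda)$ outside. Averaging over a cube of side at least $\log^Cn$, with $C$ large, proves item 4. ∎
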